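\documentclass[12pt]{amsart}
\usepackage{amssymb}
\newcommand{\Z}{{\mathbb Z}}
\newcommand{\R}{{\mathbb R}}
\newcommand{\CC}{\mathcal{C}}
\newcommand{\EE}{\mathsf{E}}
\newcommand{\FF}{\mathsf{F}}
\newcommand{\ct}{\operatorname{ct}}
\newcommand{\sh}{\operatorname{sh}}
\newcommand{\Res}{\operatorname{Res}}
\newcommand{\pf}{\medskip\noindent{\bf Proof.}\ \ }
\newcommand{\epf}{\hfill$\triangleleft$\medskip}
\newtheorem{thm}{Theorem}
\newtheorem{lemma}{Lemma}
\newtheorem{corollary}{Corollary}

\begin{document}
\title[Gaudin Hamiltonians and Calogero--Moser cells]
{Gaudin Hamiltonians, domino tableaux,\\ and Calogero--Moser cells of type $B$}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Let $W$ be the Weyl group of type $B_n$, with positive parameters $a,b$
attached to its reflections. The joint eigenvalues of the inhomogeneous
Gaudin Hamiltonians of $W$ are labeled by the elements of $W$. Elements
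whose eigenvalues merge when the inhomogeneous term is switched off form
a Calogero--Moser left cell. We find these cells for all $n,a,b$. They
are given by domino insertion of rank $r$ if $r<b/a<r+1$, and by the
insertions of ranks $r-1$ and $r$ together if $b/a=r$. This proves the
conjecture of Bonnaf\'e and Rouquier, that Calogero--Moser left cells are
Kazhdan--Lusztig left cells, for all Weyl groups of type $B$ with equal
parameters, and also for $b/a=1/2$, $b/a=3/2$ and $b/a>n-1$. The
eigenvalues are labeled in an asymptotic zone and then followed to the
resonant values of $b/a$.
\end{abstract}

\maketitle

\section{Introduction}

\subsection{Gaudin Hamiltonians and domino tableaux}

Let $W=W_n$ be the group of permutations $w$ of $\{\pm1,\dots,\pm n\}$
with $w(-i)=-w(i)$. Its reflections are the sign changes $t_i$ and the
elements $s_{ij}$, $j\neq\pm i$, which exchange $i$ with $j$ and $-i$
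with $-j$. It is the Coxeter group of type $B_n$ with generators $t=t_1$
and $s_i=s_{i,i+1}$. For $x\in\R^n$ put $x_{-i}=-x_i$, and let
$$
\CC=\{x\in\R^n\ \vert\ 0<x_1<\dots<x_n\}\,.
$$

Fix real numbers $a,b$. The {\it Gaudin Hamiltonians} of $W$ are
$$
T_i(x)\ =\ a\sum_{j\neq\pm i}\frac{s_{ij}}{x_i-x_j}\ +\ b\,\frac{t_i}{x_i}
\ \in\ \R[W]\,,\qquad i=1,\dots,n\,,
$$
where $j$ takes both signs. For $y\in\R^n$ define operators on $\R[W]$ by
$$
H_i(x,y)\,w\ =\ y_{w(i)}\,w\ +\ w\,T_i(x)\,,\qquad w\in W\,.
$$
They commute, and they are symmetric for the scalar product in which $W$
is an orthonormal basis. For $x,y\in\CC$ their joint spectrum is simple,
see Sec.~\ref{spectrum}. Hence the joint eigenvalues have a unique
labeling $p_w(x,y)\in\R^n$ which is continuous in $x,y,a,b$ and equals
$(y_{w(1)},\dots,y_{w(n)})$ for $a=b=0$.

As $y$ tends to zero, $p_w(x,y)$ has a limit $p_w(x)$. The fibers of the
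map $w\mapsto p_w(x)$ will be called the {\it cells at} $x$. A cell
$\Gamma$ determines a joint eigenspace of the operators $H_i(x,0)$. This
eigenspace is a left ideal of dimension $|\Gamma|$. Denote its character
by $[\Gamma]$.

For $r\in\Z_{\geq0}$, domino insertion of rank $r$ is a bijection
$w\mapsto(P^r(w),Q^r(w))$ from $W$ to the pairs of standard domino
tableaux of equal shape with $n$ dominoes and $2$-core $(r,r-1,\dots,1)$,
see \cite{Ga, vL, Lam}. The $2$-quotient of the shape of such a tableau
$Q$ labels an irreducible character $\chi_Q$ of $W$. The definitions are
recalled in Sec.~\ref{comb}.

\begin{thm}\label{main}
Let $a,b>0$, let $c=b/a$, and let $r$ be the integer part of $c$.
\begin{itemize}
\item If $c$ is not an integer, then for every $x\in\CC$ the cells at $x$
are the fibers of the map $Q^r$.
\item If $c=r$, then for generic $x\in\CC$ the cells at $x$ are the classes
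of the equivalence relation generated by the two relations
$Q^{r-1}(v)=Q^{r-1}(w)$ and $Q^r(v)=Q^r(w)$.
\item In both cases $[\Gamma]=\sum_Q\chi_Q$, where $Q$ runs over the set
$Q^r(\Gamma)$.
\end{itemize}
\end{thm}

Here generic points are those outside some proper algebraic subset.

\medskip\noindent
{\bf Example.}\ \ Let $n=2$ and $s=s_1$. The identity and the longest
element are cells by themselves. The other cells are as follows.

\medskip\noindent
{\it (i)}\ \ If $b<a$, they are $\{s,ts\}$, $\{sts\}$, $\{t\}$, $\{st,tst\}$.

\medskip\noindent
{\it (ii)}\ \ If $b>a$, they are $\{s\}$, $\{ts,sts\}$, $\{t,st\}$, $\{tst\}$.

\medskip\noindent
{\it (iii)}\ \ If $b=a$, they are $\{s,ts,sts\}$, $\{t,st,tst\}$.

\medskip\noindent
Put $D=x_2^2-x_1^2$. On the two-dimensional representation $T_1(x)$ has
eigenvalues $\pm(4a^2x_2^2/D^2+b^2/x_1^2)^{1/2}$. On the representation
$s\mapsto-1$, $t\mapsto1$ it equals $2ax_1/D+b/x_1$. This number is one of
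the two eigenvalues exactly when $a=b$.

\subsection{Calogero--Moser cells and Kazhdan--Lusztig cells}

The Calogero--Moser space of a reflection group is the spectrum of the
center of its rational Cherednik algebra in the classical limit \cite{EG}.
It is a ramified covering of degree $|W|$ of the space of pairs of orbits
$(Wx,Wy)$, and the points $(x,p_w(x,y))$ form a fiber. Bonnaf\'e and
Rouquier define the {\it Calogero--Moser left cells} as the orbits of an
inertia group of this covering over the locus $y=0$, see \cite{BR1, BR2}.

The definition involves a choice of a prime ideal. By \cite{BR2}, Ch.~13,
one can choose instead a path to a generic point of that locus and follow
the eigenvalues of the operators $H_i$ along it. For a path in
$\CC\times\CC$ one obtains the cells at a generic point $x$, as defined
above.

\medskip\noindent
{\bf Conjecture} \cite{BR1, BR2}.\ \ {\it Let a finite Coxeter group with
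positive parameters be given. For a suitable choice of the prime ideal,
its Calogero--Moser left cells are its Kazhdan--Lusztig left cells.}

\medskip
Brochier, Gordon and White proved the Conjecture for the symmetric groups
\cite{BGW}. It is also known for $B_2$ \cite{BR2} and for dihedral groups
with equal parameters \cite{BG}. For $B_n$, the partition of the
irreducible characters into Calogero--Moser families was found by Gordon
and Martino \cite{GM}. We know of no earlier determination of the cells of
$B_n$ for general $n$.

On the Kazhdan--Lusztig side the following is known. The weights are $a$
for the generators $s_i$ and $b$ for $t$.

\begin{thm}\label{KL}
If $c\in\{1/2,\,1,\,3/2\}$ or $c>n-1$, then the Kazhdan--Lusztig left cells
of $W$ are the subsets described in the first two parts of Theorem \ref{main}.
\end{thm}

For $c=1$ this is Garfinkle's classification \cite{Ga} in the form given to
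it by Pietraho \cite{P1}. For $c=1/2,\,3/2$ see \cite{BGIL}, and for $c>n-1$
see \cite{BI, Bo1}.

\medskip\noindent
{\bf Corollary of Theorems \ref{main} and \ref{KL}.}\ \
{\it For every $n$, the Conjecture holds for the Weyl group of type $B_n$
with equal parameters. It also holds if $b/a=1/2$, $b/a=3/2$ or $b/a>n-1$.}

\medskip\noindent
{\bf Remarks.}

\medskip\noindent
1. Bonnaf\'e, Geck, Iancu and Lam conjectured that Theorem \ref{KL} holds
for all $c>0$ \cite{BGIL}. This is deduced from Lusztig's conjectures
P1--P15 of \cite{Lu} in \cite{Bo2, P3}. Thus for the remaining values of $c$,
Theorem \ref{main} reduces the Conjecture to a statement about Hecke algebras
alone. We do not prove that statement. We also do not treat $b=0$, which is
type $D$.

\medskip\noindent
2. Some authors use $-T_i$ in place of $T_i$. This leaves the cells unchanged
and multiplies their characters by the sign character.

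\subsection{Cellular characters and simplicity of the spectrum}

The characters $[\Gamma]$ for generic $x$ are called {\it cellular}. Lusztig's
{\it constructible} characters of $W$ are the irreducible characters if
$c\notin\Z$. If $c\in\Z_{>0}$, they are the cup characters defined in
Sec.~\ref{cups}, see \cite{Lu}, Ch.~22, and \cite{LM}.

\begin{thm}\label{char}
For all $a,b>0$, a character of $W$ is cellular if and only if it is
constructible.
\end{thm}

Cellular characters were compared with vectors of a Fock space by Lacabanne
\cite{La} and by Jacon and Lacabanne \cite{JL}, who showed that constructible
characters of type $B$ are cellular. For $c=1$, the formula for $[\Gamma]$ in
Theorem \ref{main} is the one found by McGovern for Kazhdan--Lusztig cells
\cite{McG}.

Constructible characters of type $B$ are multiplicity free. This gives

\medskip\noindent
{\bf Corollary of Theorem \ref{char}.}\ \
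{\it For $a,b>0$ and generic $x$, the Hamiltonians $T_i(x)$ have simple joint
spectrum on every irreducible representation of $W$.}

\subsection{The asymptotic zone and resonances}

The plan of the proof is taken from the count of Bethe vectors in the $sl_2$
Gaudin model by Scherbak and Varchenko \cite{SV}. They bound the number of
critical points from below in the zone $z=(s,s^2,\dots,s^n)$, $s\gg1$, where
by \cite{RV} the points are labeled by iterated singular vectors. They bound
it from above by moving an exponent to an integer and recording which points
are lost.

Here the ratio $c$ plays the role of the exponent. For $c\notin\Z$ we place
both $x$ and $y$ in such a zone, and the eigenvectors are labeled by pairs of
tableaux. Moving one coordinate $x_n$ out to infinity then produces the local
rule of domino insertion. When $c$ tends to an integer, the mergers forced by
the two adjacent intervals bound the number of eigenvalues from above, and the
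zone bounds it from below.

Gaudin limits were first related to an insertion algorithm in type $A$, through
crystals, in \cite{BGW}. The argument below does not use that result.

\section{Nonresonant parameters}

Multiplying $a,b$ by a positive constant amounts to rescaling $y$ and $p_w$.
So, except when $a,b$ are deformed to zero, we take $a=1/2$, $b=c/2$.

\subsection{Tableaux and growth rules}\label{comb}

The irreducible representations $V_\lambda$ of $W$, with characters
$\chi_\lambda$, are real and are labeled by the bipartitions
$\lambda=(\lambda^+,\lambda^-)$ of $n$. The box in row $k$ and column $l$ of
$\lambda^\pm$ has {\it content} $\ct=l-k\pm c/2$. The Jucys--Murphy elements
$$
J_i\ =\ \frac12\sum_{0<|j|<i}s_{ij}\ +\ \frac c2\,t_i
$$
commute with each other, and $J_n$ commutes with $W_{n-1}$. The restriction of
$V_\lambda$ to $W_{n-1}$ is the sum of the $V_\mu$ with $\lambda/\mu$ a single
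box. On $V_\mu$ the element $J_n$ acts by $\ct(\lambda/\mu)$, and $t_n$ acts by
the sign of the component containing that box \cite{Ra}. So $V_\lambda$ has an
orthonormal eigenbasis of $J_1,\dots,J_n$ labeled by standard bitableaux.

Let $c\notin\Z$. Then a standard bitableau is determined by its sequence of
contents. For a bipartition $\mu$, let
$$
\alpha_0>\alpha_1>\dots>\alpha_{k+1}\,,\qquad \beta_1>\dots>\beta_k
$$
be the contents of its addable and of its removable boxes. These numbers are
pairwise distinct. For $|\mu|=n-1$ put
$$
G_\pm(z)\ =\ \sum_\lambda\frac{\dim V_\lambda}{n\dim V_\mu}\cdot
\frac1{z-\ct(\lambda/\mu)}\,,
$$
where $\lambda$ is obtained by adding a box to $\mu^\pm$. The coefficients are
the Plancherel transition probabilities of the partition $\mu^\pm$. By Kerov's
formula \cite{K}, $G_\pm$ is a ratio of monic polynomials with simple zeros at
the removable contents of $\mu^\pm$ and simple poles at the addable ones. Hence
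\begin{equation}\label{kerov}
G_+G_-=B/A\,,\qquad A(z)=\prod_{l=0}^{k+1}(z-\alpha_l)\,,\qquad
B(z)=\prod_{l=1}^{k}(z-\beta_l)\,.
\end{equation}

Now let $c=r+1/2$. Encode a partition $\Lambda$ by its set of {\it beads}
$\{\Lambda_k-k+1/2\}_{k\geq1}$, and call the other half-integers {\it gaps}.
To a bipartition $\lambda$ assign the partition with the beads
$2(\lambda^\pm_k-k)+1\pm c$. This is the inverse of the $2$-quotient map on
partitions with $2$-core $(r,\dots,1)$. Adding a box of content $\gamma$ moves
a bead from $2\gamma-1$ to $2\gamma+1$, that is, it adds a domino. In this way
we identify standard domino tableaux of rank $r$ with standard bitableaux.

Domino insertion is given by the following growth rules \cite{vL, Lam}. To
$w\in W$ attach shapes $\Lambda(i,j)$, $0\leq i,j\leq n$, equal to the core if
$ij=0$. Write
$$
\rho=\Lambda(i-1,j-1),\quad\mu=\Lambda(i-1,j),\quad\nu=\Lambda(i,j-1),\quad
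\lambda=\Lambda(i,j)\,.
$$
\begin{itemize}
\item[(D1)] If $w(i)=j$, then $\lambda$ is $\mu$ with a horizontal domino added
to the first row. If $w(i)=-j$, a vertical domino is added to the first column.
In the other rules $|w(i)|\neq j$.
\item[(D2)] If $\mu=\rho$, then $\lambda=\nu$. If $\nu=\rho$, then $\lambda=\mu$.
\item[(D3)] If $\rho,\mu,\nu$ are distinct, then $\lambda$ is the unique shape
obtained from both $\mu$ and $\nu$ by adding a domino.
\item[(D4)] If $\mu=\nu\neq\rho$ and $\mu/\rho$ is horizontal, then $\lambda/\mu$
is a horizontal domino in the next row. If $\mu/\rho$ is vertical, then
$\lambda/\mu$ is a vertical domino in the next column.
\end{itemize}
The tableau $Q^r(w)$ is the chain $(\Lambda(i,n))_i$, and $P^r(w)$ is the chain
$(\Lambda(n,j))_j$.

\begin{lemma}\label{order}
In terms of bipartitions with $c=r+1/2$, rules {\rm(D1)} and {\rm(D4)} read
\begin{equation}\label{rule}
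\ct(\lambda/\mu)=
\begin{cases}
\alpha_0&\text{if } w(i)=j,\\
\alpha_l&\text{if } \ct(\mu/\rho)=\beta_l,\\
\alpha_{k+1}&\text{if } w(i)=-j.
\end{cases}
\end{equation}
\end{lemma}

\pf
Locate a domino at the half-integer $q=2\gamma$ over which the bead jumps. It is
addable if $q-1$ is a bead and $q+1$ is a gap, and removable in the opposite
case. It is horizontal if $q$ is a gap and vertical if $q$ is a bead.

So the addable and removable dominoes of $\mu$ are located exactly at the ends
of the maximal runs of at least two gaps or at least two beads. A finite run has
a removable domino at one end and an addable domino at the other, and (D4) sends
the first to the second. The ends of the two infinite runs are the dominoes of
(D1). The runs are disjoint, so this correspondence preserves the order.
\epf

\subsection{The spectrum of the Hamiltonians}\label{spectrum}

For a positive root $\alpha$ let $k_\alpha$ be the parameter, $a$ or $b$, of the
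reflection $s_\alpha$. For $\xi,\eta\in\R^n$ and $x,y\in\CC$ put
$$
T_\xi(x)=\sum_\alpha k_\alpha\frac{(\alpha,\xi)}{(\alpha,x)}\,s_\alpha\,,
$$
$$
H_\xi\,w=(w\xi,y)\,w+w\,T_\xi(x)\,,\qquad
H^\vee_\eta\,w=(wx,\eta)\,w+T_\eta(y)\,w\,.
$$
Coordinate vectors give $T_i$, $H_i$ and the dual operators $H_j^\vee$. The
elements $T_\xi(x)$ commute with each other \cite{Ch}.

\begin{lemma}\label{cyc}
Let $a,b\in\R$ and $x,y\in\CC$.
\begin{itemize}
\item The operators $H_\xi$ commute and have simple joint spectrum.
\item They commute with the operators $H^\vee_\eta$.
\item Every joint eigenspace of the $H_i(x,0)$ contains some irreducible
representation with multiplicity exactly one.
\end{itemize}
\end{lemma}

The passage from a cyclic vector to simple spectrum is as in \cite{MTV}. The
last part is a form of the theorem on minimal $b$-invariants in \cite{BR2}.

\pf
Let $S$ be the algebra of polynomial functions on $\R^n$. Regard $\xi$ as a
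linear function, and consider the operators $\hat H_\xi=\xi+T_\xi(x)$ on $S$.
The commutator
$$
[\xi,T_\eta(x)]=\sum_\alpha k_\alpha
\frac{(\alpha,\xi)(\alpha,\eta)}{(\alpha,x)}\,\alpha^\vee s_\alpha
$$
is symmetric in $\xi,\eta$. Hence the $\hat H_\xi$ commute. For a polynomial $f$,
the function $f(\hat H)\cdot1$ is $f$ plus terms of lower degree. So $S$ is a
cyclic module over the algebra generated by the $\hat H_\xi$.

The map $f\mapsto\sum_wf(w^{-1}y)\,w$ is onto $\R[W]$ and takes $\hat H_\xi$ to
$H_\xi$. Thus the $H_\xi$ commute and have a cyclic vector. They are symmetric,
so their joint spectrum is simple.

The commutator $[H_\xi,H^\vee_\eta]$ sends $w$ to
$$
\sum_\alpha k_\alpha(\alpha,\xi)(w\alpha^\vee,\eta)\,ws_\alpha\ -\
\sum_\beta k_\beta(\beta,\eta)(w\xi,\beta^\vee)\,s_\beta w\,.
$$
The terms with $\beta=\pm w\alpha$ cancel.

Let $p$ be a joint eigenvalue of $T(x)$, and let $m_\lambda$ be its multiplicity
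on $V_\lambda$. The corresponding eigenspace in $\R[W]$ has character
$\sum m_\lambda\chi_\lambda$. The coinvariant algebra $M=\bigoplus M_d$ is a
quotient module of $S$, so it is cyclic. The subspaces $M_{\geq d}$ are
submodules, and $\hat H_\xi$ acts on $M_{\geq d}/M_{>d}=M_d$ as $T_\xi(x)$.

Take the least $d$ for which $p$ occurs in $M_d$. The generalized $p$-eigenspace
of $M$ is cyclic, lies in $M_{\geq d}$, and maps onto the $p$-eigenspace of
$M_d$. The latter is therefore one-dimensional. This says that
$\sum m_\lambda[M_d:V_\lambda]=1$, so some $m_\lambda$ equals one.
\epf

The set of all $(x,y,a,b)\in\CC\times\CC\times\R^2$ is convex. So the eigenlines
form continuous families $\ell_w(x,y)$, with $\ell_w=\R w$ for $a=b=0$. They are
also eigenlines of the $H^\vee_j$. The involution $w\mapsto w^{-1}$ of $\R[W]$
takes $H^\vee(x,y)$ to $H(y,x)$. By continuity it takes $\ell_w(x,y)$ to
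$\ell_{w^{-1}}(y,x)$.

Near a point with $y=0$, the $p_w(x,y)$ lie in small disjoint neighborhoods of
the limiting eigenvalues. By convexity each $p_w$ stays in one of them. Thus
$p_w$ extends to $y=0$, continuously in all the variables. The sum of the lines
$\ell_w$, $w\in\Gamma$, tends to the eigenspace of the cell $\Gamma$.

\begin{lemma}\label{const}
The cells at $x$ and their characters do not depend on $(x,c)\in\CC\times(r,r+1)$.
These characters are irreducible.
\end{lemma}

\pf
We recall some facts about the Cherednik algebra, see \cite{EG, BR2}. A central
element $z$ is a function $z(x,p)$ on the complement of the mirrors. On the fiber
over $x$ of the standard module attached to $V_\lambda$, it acts as $z(x,T(x))$.
If $z$ has degree zero, it acts on the standard module by a scalar. Two
representations with the same scalars belong to one Calogero--Moser family. For
$c\notin\Z$ every family has just one element \cite{GM, Ma}.

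It follows that $T(x)$ has no common joint eigenvalue on two different irreducible
representations. By the last part of Lemma \ref{cyc}, every eigenspace is
irreducible. So the number of cells is $\sum_\lambda\dim V_\lambda$ for all
$(x,c)$. By continuity, the partition at a nearby point refines the partition at
a given point. Hence the two coincide, and so do the characters.
\epf

\subsection{The asymptotic zone}\label{zone}

Until the end of this section $c=r+1/2$. The number $\delta>0$ is small, and the
constants in $O(\delta)$ depend only on $n$ and $c$. Consider in $\CC\times\CC$
the regions
$$
Z:\ \ x_i<\delta x_{i+1}\ \ (i<n),\ \ x_ny_n<\delta\,;\qquad
Z':\ \ x_i<\delta x_{i+1}\ \ (i<n),\ \ x_{n-1}y_n<\delta\,.
$$
They are convex in logarithmic coordinates, and $Z\subset Z'$. The operator
$x_iH_i$ differs by $O(\delta)$ from right multiplication by $J_i$. This holds on
$Z$ for all $i$, and on $Z'$ for $i<n$.

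Expand a unit vector of $\ell_w$ in joint eigenvectors of the right multiplications
by $J_1,\dots,J_n$. We see that on $Z$ the eigenvalues of the $x_iH_i$ on $\ell_w$
are $O(\delta)$-close to the contents of a standard bitableau, and that $\ell_w$ is
$O(\delta)$-close to the corresponding joint eigenspace. Since $Z$ is connected,
this bitableau depends only on $w$. Denote it by $Q(w)$.

Put $P(w)=Q(w^{-1})$. It describes in the same way the operators $y_jH_j^\vee$ and
the left multiplications by the $J_j$, in the region $(y,x)\in Z$. The two regions
intersect. The joint eigenspaces of the left and right multiplications together are
lines, one for each pair of bitableaux of equal shape. The $\ell_w$ are mutually
orthogonal. Hence $w\mapsto(P(w),Q(w))$ is a bijection onto the set of such pairs.
Denote the common shape by $\sh w$.

\begin{lemma}\label{fibers}
The cells are the fibers of $Q$. The cell of $w$ has character $\chi_{\sh w}$.
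\end{lemma}

\pf
Let $y$ tend to zero inside $Z$. Elements with different $Q(w)$ have different
$p_w(x)$. By the proof of Lemma \ref{const}, there are as many cells as standard
bitableaux. The eigenspace of the cell of $w$ is close to the eigenspace of the right
multiplications by the $J_i$ labeled by $Q(w)$. The latter is a left ideal isomorphic
to $V_{\sh w}$.
\epf

The {\it pattern} of a subword of $w(1),\dots,w(n)$ is the signed permutation with
the same signs and the same order of absolute values. Let $w'$ be the pattern of $w$
with the last letter erased, and let $w''$ be the pattern of $w$ with the letter
$\pm n$ erased. For $m=w(n)$, the map $v\mapsto v'$ identifies the coset
$\{v\ \vert\ v(n)=m\}$ with $W_{n-1}$. Let $y^{(m)}$ be $y$ with the coordinate
$y_{|m|}$ omitted, and let $x'=(x_1,\dots,x_{n-1})$.

\begin{lemma}\label{restr}
\ 
\begin{itemize}
\item As $x_n\to\infty$, the line $\ell_w(x,y)$ tends to the line
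$\ell_{w'}(x',y^{(m)})$ placed in the coset of $w$.
\item Erasing the last box of $Q(w)$ gives $Q(w')$. Erasing the last box of $P(w)$
gives $P(w'')$.
\end{itemize}
\end{lemma}

\pf
The operators $H_i$ extend continuously to $x_n=\infty$. There $H_n$ acts on the coset
$v(n)=m$ by the scalar $y_m$. On this coset $H_1,\dots,H_{n-1}$ become the operators of
$W_{n-1}$ with arguments $x',y^{(m)}$. So the spectrum remains simple at $x_n=\infty$
for all $a,b$, and the families $\ell_w$ extend continuously. The first statement holds
for $a=b=0$, and hence always.

The tableau of size $n-1$ which labels the eigenvalues of $x_1H_1,\dots,x_{n-1}H_{n-1}$
on $\ell_w$ is constant on $Z'$. On $Z$ it is $Q(w)$ without its last box, and for
$x_n\to\infty$ it is $Q(w')$. The statement on $P$ follows by inversion.
\epf

\subsection{Main statement on the labels}

\begin{thm}\label{ins}
If $c=r+1/2$, then $P(w)=P^r(w)$ and $Q(w)=Q^r(w)$ for all $w\in W$.
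\end{thm}

The proof occupies Sections \ref{model} and \ref{pins}. Together with Lemmas
\ref{const} and \ref{fibers}, Theorem \ref{ins} gives Theorems \ref{main} and
\ref{char} for $c\notin\Z$.

\subsection{A model operator}\label{model}

Define an operator $\Pi$ on $\R[W]$ by $\Pi v=\pm v$ if $v(n)=\pm n$, and $\Pi v=0$
for the other $v\in W$. It commutes with the left and right multiplications by
$W_{n-1}$. For $u\geq0$ put
$$
M(u)\,v\ =\ u\,\Pi v+J_n\,v\,.
$$
Fix a standard bitableau of shape $\mu$, $|\mu|=n-1$. Let $K\subset\R[W]$ be the
corresponding joint eigenspace of the right multiplications by $J_1,\dots,J_{n-1}$.
It is preserved by $M(u)$.

\begin{lemma}\label{flow}
\ 
\begin{itemize}
\item Every eigenvalue of $M(u)$ on $K$ is one of $\beta_1,\dots,\beta_k$ or a root of
$A(z)-u^2B(z)$.
\item For every $u\geq0$ these roots $z_0(u)>\dots>z_{k+1}(u)$ are real, simple and
different from $\beta_1,\dots,\beta_k$.
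\item We have $z_l(0)=\alpha_l$. As $u\to\infty$, $z_0\to+\infty$, $z_{k+1}\to-\infty$,
and $z_l\to\beta_l$ for $1\leq l\leq k$.
\end{itemize}
\end{lemma}

\pf
The left module $K$ is induced from $K_0=K\cap\R[W_{n-1}]\simeq V_\mu$. So it is the sum
of the $V_\lambda$ with $\lambda/\mu$ a box. On $K$ the operator $\Pi$ is the orthogonal
projector onto $K_0$ minus the one onto $t_nK_0$.

Decompose $K$ under the left action of $W_{n-1}$. A type $\nu\neq\mu$ occurs only in
$V_\lambda$ with $\lambda=\mu\cup\nu$. On it $\Pi=0$, and $J_n$ acts by
$\ct(\lambda/\nu)$. The box $\lambda/\nu$ is a removable box of $\mu$.

The component of type $\mu$ is $V_\mu\otimes N$. Here $N$ has an orthonormal basis
labeled by the $\lambda$, in which $J_n$ and $t_n$ are diagonal. We have
$K_0=V_\mu\otimes\varphi$ for a unit vector $\varphi\in N$. Evaluate on a unit vector of
$K_0$ the quadratic form of the central idempotent of $V_\lambda$. Only the elements of
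$W_{n-1}$ contribute, and we get
$$
\varphi_\lambda^2=\frac{\dim V_\lambda}{2n\dim V_\mu}\,.
$$
Write $\varphi=\varphi_++\varphi_-$ with $t_n\varphi_\pm=\pm\varphi_\pm$. On $N$ we have
$$
\Pi=2\,(\varphi_+\varphi_-^{\,T}+\varphi_-\varphi_+^{\,T})\,,\qquad
2\,(\varphi_\pm,(z-J_n)^{-1}\varphi_\pm)=G_\pm(z)\,.
$$
By (\ref{kerov}), the characteristic polynomial of $M(u)$ on $N$ is
$A\,(1-u^2G_+G_-)=A-u^2B$. Its roots are real since $M(u)$ is symmetric.

The polynomials $A$ and $B$ are coprime, so no root equals a $\beta_l$. For $u>0$ a root
satisfies $G_+G_-=u^{-2}$. At such a point $G_+$ and $G_-$ have the same sign, and both
have negative derivative. Hence $(G_+G_-)'\neq0$ and the root is simple. As $u\to\infty$,
$k$ roots tend to the roots of $B$, and the other two are asymptotic to $\pm u$.
\epf

\subsection{Proof of Theorem \ref{ins}}\label{pins}

Let $\Lambda(i,j)$ be the shape of the pattern formed by the letters $w(h)$ with $h\leq i$
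and $|w(h)|\leq j$. By Lemma \ref{restr}, the chains $(\Lambda(i,n))_i$ and
$(\Lambda(n,j))_j$ are $Q(w)$ and $P(w)$, and neighboring shapes differ by at most one box.
Rule (D2) holds because in its cases the patterns coincide in pairs. Rule (D3) holds because
two distinct bipartitions have at most one common cover.

It remains to check (\ref{rule}). Replacing $w$ by a pattern, we may assume that $i=j=n$.
Thus $\lambda=\sh w$ and $\sh w'=\sh w''=\mu$. Let $\ct(\lambda/\mu)=\alpha_l$, and let $K$
be the space of Sec.~\ref{model} for the tableau $Q(w')$.

Fix $x'$ and $y$ with
$$
x_h<\delta x_{h+1}\ \ (h<n-1),\qquad y_h<\delta y_{h+1}\ \ (h<n),\qquad
x_{n-1}y_n<\delta^3\,.
$$
Let $x_n$ vary so that $u=x_ny_n$ runs over $[\delta^2,\infty)$. This path lies in $Z'$, and
along it
$$
y_nH_n^\vee=M(u)+O(\delta)
$$
uniformly in $u$. Let $\theta(u)$ be a unit vector of $\ell_w$, continuous in $u$, and let
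$z(u)$ be the eigenvalue of $y_nH_n^\vee$ on it. Then $(M(u)-z(u))\theta(u)=O(\delta)$.

The vector $\theta(u)$ is $O(\delta)$-close to $K$, and the orthogonal projector onto $K$
commutes with $M(u)$. Therefore $z(u)$ is $O(\delta)$-close to the spectrum of $M(u)$ on $K$,
uniformly in $u$. At $u=\delta^2$ the number $z(u)$ is $O(\delta)$-close to the last content
of $P(w)$, which is $\alpha_l$.

Choose small disjoint closed intervals centered at $\beta_1,\dots,\beta_k$. Choose $U$ so that
for $u\geq U$ each of $z_1(u),\dots,z_k(u)$ lies in the middle half of its interval, while
$z_0(u)>1$ and $z_{k+1}(u)<-1$ are at distance more than $1$ from all the intervals. On
$[0,U]$ the functions $z_0,\dots,z_{k+1}$ and the constants $\beta_1,\dots,\beta_k$ stay a
positive distance apart, by Lemma \ref{flow}. These choices do not involve $\delta$.

For small $\delta$, the continuous function $z(u)$ therefore follows $z_l(u)$ up to $u=U$.
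After that it tends to $+\infty$ if $l=0$, tends to $-\infty$ if $l=k+1$, and otherwise stays
in the interval around $\beta_l$.

We now compute the limit of $z(u)$ in another way. By Lemma \ref{restr}, $\theta(u)$ tends to
a vector $\theta_\infty$ supported on the coset $v(n)=m$, where $m=w(n)$. By symmetry of
$H_n^\vee$,
\begin{equation}\label{pair}
z(u)\,(\theta(u),\theta_\infty)=(\theta(u),\,y_nH_n^\vee\theta_\infty)\,.
\end{equation}

\medskip\noindent
(1)\ \ Let $m=\pm n$. Then $y_nH_n^\vee\theta_\infty=\pm u\theta_\infty+O(1)$, so
$z(u)\to\pm\infty$. Hence $l=0$ if $w(n)=n$, and $l=k+1$ if $w(n)=-n$.

\medskip\noindent
(2)\ \ Let $|m|<n$. Then $H_n^\vee\theta_\infty$ does not depend on $x_n$, and (\ref{pair})
gives $z(u)\to y_n(\theta_\infty,H_n^\vee\theta_\infty)$. The terms $s_{n,\pm m}$ of $H_n^\vee$
move the coset to other cosets and do not contribute. The remaining terms form the operator
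$H_{n-1}^\vee(x',y^{(m)})$ of the group $W_{n-1}$. Since $\theta_\infty$ spans
$\ell_{w'}(x',y^{(m)})$, the limit is $O(\delta)$-close to the last content of $P(w')$. By Lemma
\ref{restr} this content is $\ct(\mu/\rho)$. Hence $\ct(\mu/\rho)=\beta_l$.

\medskip
This proves (\ref{rule}). By Lemma \ref{order}, the shapes $\Lambda(i,j)$ obey all the rules of
domino insertion.
\epf

\section{Resonant parameters}

In this section $c=r$ is a positive integer.

\subsection{Cup characters}\label{cups}

For a bipartition $\lambda$ put $B^\pm=\{\lambda^\pm_k-k+(1\pm r)/2\}_{k\geq1}$. Mark a point of
$\Z+(r+1)/2$ by $\times$ if it lies in both sets, by $\circ$ if it lies in neither, and by $\pm$
if it lies only in $B^\pm$. The points marked by signs are called {\it singles}. There are $r$
more pluses than minuses. The positions of the marks $\times$ and $\circ$ form the {\it block}
of $\lambda$.

\medskip\noindent
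{\bf Definition.}\ \ A {\it cup diagram} on a block with $2k+r$ singles consists of $k$
noncrossing cups joining $2k$ of the singles in pairs. The other $r$ singles are called
{\it rays}, and no ray may lie between the ends of a cup. An {\it orientation} gives the sign $+$
to the rays and opposite signs to the two ends of each cup. The {\it cup character} of the
diagram is the sum of $\chi_\lambda$ over the $2^k$ orientations.

\medskip
This is the description of \cite{Lu, LM}, in the diagrams of \cite{BS}.

Let $\FF_i$ be the linear operator on characters which adds a box of content $i$ in all possible
ways. It changes the marks at the places $(i-1/2,\,i+1/2)$ by the rules
\begin{equation}\label{moves}
\begin{array}{ll}
(\times,\circ)\mapsto(+,-)+(-,+)\,,\qquad&(\epsilon,\circ)\mapsto(\circ,\epsilon)\,,\\
(\epsilon,-\epsilon)\mapsto(\circ,\times)\,,&(\times,\epsilon)\mapsto(\epsilon,\times)\,,
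\end{array}
\end{equation}
where $\epsilon=\pm$, and it sends the other pairs to zero. The operator $\EE_i$, which removes a
box of content $i$, obeys the mirror images of these rules. We have $\Res=\sum_i\EE_i$.

\begin{lemma}\label{TL}
Each of $\FF_i,\EE_i$ sends a cup character to zero, to a cup character, or to twice a cup
character.
\end{lemma}

\pf
The first rule in (\ref{moves}) creates a cup, and the two rules on the right move a single. Suppose
both places are singles. If they are the ends of one cup, the cup disappears and a factor $2$
appears. If they lie on two cups, these are joined into one. If they are a ray and an end of a cup,
the other end of the cup becomes a ray. If they are two rays, the result is zero.
\epf

For characters, $\phi\leq\psi$ will mean that $\psi-\phi$ has nonnegative coefficients. All cup
characters of a block have the same number of constituents. This gives
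\begin{equation}\label{rigid}
\text{\it a sum of cup characters which is $\leq N\gamma$ is a multiple of $\gamma$}
\end{equation}
for every cup character $\gamma$ and every $N$.

\subsection{Merging eigenvalues}

A {\it class} will mean a class of the equivalence relation in the second part of Theorem
\ref{main}. For a union of classes $\Sigma$, put $\chi_\Sigma=\sum\chi_Q$, where $Q$ runs over
$Q^r(\Sigma)$.

\begin{lemma}\label{merge}
For every $x\in\CC$, each cell $\Gamma$ at $x$ is a union of classes, and $[\Gamma]=\chi_\Gamma$.
\end{lemma}

\pf
An equality $p_v(x)=p_w(x)$ which holds for all $c$ in $(r-1,r)$, or for all $c$ in $(r,r+1)$, holds
also for $c=r$. As $c$ decreases to $r$, the sum of the eigenspaces of the cells contained in $\Gamma$
tends to the eigenspace of $\Gamma$. Now apply Theorem \ref{main} for $c\notin\Z$.
\epf

So the number of eigenvalues is at most the number of classes. The opposite bound is

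\begin{thm}\label{res}
For every $n$ there is $x\in\CC$ such that each cell at $x$ is a single class. The character of each
class is a cup character.
\end{thm}

Theorem \ref{res} is proved in Sec.~\ref{pres}. Its second statement is also a result of Pietraho
\cite{P2}; we obtain it in the course of the induction.

\subsection{Characters of classes}

\begin{lemma}\label{resclass}
If $\Sigma$ is a class of $W_n$, then $\Res\chi_\Sigma$ is a sum of characters of classes of $W_{n-1}$.
\end{lemma}

\pf
For any rank, the growth rules compute the chain $(\Lambda(i,n))_i$ from the chain
$(\Lambda(i,n-1))_i$ and the number $w^{-1}(n)$. So the $Q$-tableau of $w$ is determined by
$w^{-1}(n)$ and the $Q$-tableau of $w''$. Hence $\Sigma$ is a disjoint union of sets
$$
\{w\ \vert\ w^{-1}(n)=h,\ w''\in\Sigma''\}\,,
$$
where the $\Sigma''$ are classes of $W_{n-1}$.

Fix a standard bitableau $P$ of shape $\nu$, $|\nu|=n-1$, and count the $w\in\Sigma$ with
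$P^r(w'')=P$. The tableau $P^r(w'')$ is $P^r(w)$ without its last box. So this number is the
multiplicity of $\chi_\nu$ in $\Res\chi_\Sigma$. By the decomposition above, it is also the
multiplicity of $\chi_\nu$ in $\sum\chi_{\Sigma''}$.
\epf

\begin{lemma}\label{full}
Assume that the characters of all classes of $W_{n-1}$ are cup characters. Let $\Sigma$ be a class
of $W_n$ with $\chi_\Sigma\leq\FF_i\gamma$ for a cup character $\gamma$. Write $\FF_i\gamma=\eta$ or
$2\eta$, where $\eta$ is a cup character. Then $\chi_\Sigma$ is a multiple of $\eta$.
\end{lemma}

\pf
Let $\eta$ have $k$ cups; we may assume $k\geq1$. Identify the orientations with the points
$o\in(\Z/2)^k$, and let $m(o)$ be the coefficient of $o$ in $\chi_\Sigma$. We must show that $m$ is
constant.

For different $j$, the characters $\EE_j\chi_\Sigma$ lie in different blocks. By Lemma
\ref{resclass}, each of them is a sum of cup characters. Also $\EE_j\chi_\Sigma\leq2\EE_j\eta$. By
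Lemma \ref{TL} and (\ref{rigid}), {\it $\EE_j\chi_\Sigma$ is proportional to $\EE_j\eta$ for every $j$.}

\medskip\noindent
(1)\ \ Suppose the block has adjacent marks $(\circ,\epsilon)$, $(\epsilon,\times)$ or
$(\circ,\times)$. The corresponding $\EE_j$ sends different orientations to nonzero multiplicity free
characters with no common constituents. Hence $m$ is constant.

\medskip
Otherwise the block consists of crosses, then $2k+r$ consecutive singles, then circles.

\medskip\noindent
(2)\ \ Suppose the singles are consecutive and $k\geq2$. Apply $\EE_j$ at two adjacent singles. If
they are the ends of one cup, we find that $m(o)+m(o')$ is constant, where $o'$ is $o$ with this cup
reversed. If they lie on two cups, or on a cup and a ray, we find that $m$ is constant on the affine
hyperplane where their signs are opposite.

Take an innermost cup and a single adjacent to it from outside. Let $L$ be the corresponding
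hyperplane. Reversing this cup exchanges $L$ with its complement. Hence $m$ is constant on $L$ and
constant on the complement.

The linear parts of the equations of all our hyperplanes are $o_C+o_{C'}$ for adjacent cups $C,C'$,
and $o_C$ for a cup $C$ adjacent to a ray. There is at least one ray, so these forms span the dual
space. Since $k\geq2$, one of the hyperplanes is not parallel to $L$. It meets both $L$ and its
complement. Hence $m$ is constant.

\medskip\noindent
(3)\ \ Suppose the singles are consecutive and $k=1$. Then $n=r+1$, and in every bipartition of the
block $\lambda^+$ is a column and $\lambda^-$ is a row.

If a bipartition has a minus at the place $h$, then $\lambda^-$ has at least $(r+1)/2+h$ columns and
$\lambda^+$ has at least $(r+1)/2-h$ rows. So bipartitions of $r$ have no minuses. Thus $\gamma$ is
irreducible and $\FF_i\gamma=\eta$. It suffices to show that $Q^r(\Sigma)$ contains tableaux of two
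different shapes.

Take $Q_1\in Q^r(\Sigma)$. Without its last box it has a shape $\mu=((1^p),(q))$, $p+q=r$. The last box
lengthens either the column or the row. Let $Q_2$ be the tableau obtained by making the other choice.

The contents for $c=r-1/2$ and for $c=r+1/2$ put two boxes in different orders only if the boxes lie
in different components and have equal contents for $c=r$. This does not happen for the addable boxes
of a bipartition of size less than $r$, nor for the removable boxes of a bipartition of size at most
$r$. For the addable boxes of $\mu$ it happens only for the two boxes just described.

By (\ref{rule}), for any $w\in W_n$ the arrays of ranks $r-1$ and $r$, viewed as arrays of bipartitions,
agree at all $(i,j)\neq(n,n)$. Suppose $Q^r(w)$ is $Q_1$ or $Q_2$, and let $\nu=\Lambda(n,n-1)$. If
$\nu\neq\mu$, then $Q^{r-1}(w)=Q^r(w)$ by (D3). If $\nu=\mu$, then by (\ref{rule}) $Q^{r-1}(w)$ is the
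other one of $Q_1,Q_2$.

For $e=1,2$ choose $w_e$ with $P^r(w_e)=Q^r(w_e)=Q_e$. Then $Q^{r-1}(w_1)=Q_2$ and $Q^{r-1}(w_2)=Q_1$.
Since $r\geq1$, one of the shapes of $Q_1,Q_2$ has two nonempty components, and so has a second
removable box. Hence there is $w_3$ with $Q^r(w_3)\in\{Q_1,Q_2\}$ and $\nu\neq\mu$. It has the same
$Q^r$ as one of $w_1,w_2$ and the same $Q^{r-1}$ as the other. So $w_1$ and $w_2$ both lie in $\Sigma$.
\epf

\subsection{Proof of Theorem \ref{res}}\label{pres}

We use induction on $n$, starting from the trivial group. Let $x'$ be a point given by the Theorem for
$W_{n-1}$, and let $x=(x',x_n)$. As $x_n\to\infty$, the elements $T_1(x),\dots,T_{n-1}(x)$ tend to the
Hamiltonians of $W_{n-1}$ at $x'$, and $x_nT_n(x)$ tends to $J_n$.

Consider the right multiplications by these limits. To get a joint eigenspace, one induces to $W_n$ an
eigenspace of $W_{n-1}$ and takes in it the eigenspace of $J_n$ with some eigenvalue $i$. Its character
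is $\FF_i\gamma$, where $\gamma$ is the character of a cell at $x'$. By induction $\gamma$ is a cup
character.

Fix a large $x_n$. The eigenspaces at $x$ whose eigenvalues are close to a given limiting eigenvalue add
up to a module isomorphic to the limiting eigenspace. Thus each nonzero $\FF_i\gamma$ is a sum of
characters of cells at $x$, and every cell occurs in one of these sums.

Let $\Gamma$ be a cell at $x$. By Lemma \ref{TL}, $[\Gamma]\leq\FF_i\gamma\leq2\eta$ for a cup character
$\eta$. By Lemmas \ref{merge} and \ref{full}, $\Gamma$ is a union of classes, and the character of each
of them is a positive multiple of $\eta$. By the last part of Lemma \ref{cyc}, $[\Gamma]\neq2\eta$.
Hence $\Gamma$ is a single class and $[\Gamma]=\eta$.
\epf

\subsection{Proof of Theorems \ref{main} and \ref{char} for $c=r$}

The number of cells at $x$ is the dimension of the algebra generated by $T_1(x),\dots,T_n(x)$. So it
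takes its maximal value outside a proper algebraic subset. By Lemma \ref{merge} and Theorem \ref{res},
this value is the number of classes. Lemma \ref{merge} now gives Theorem \ref{main}.

By Theorem \ref{res}, cellular characters are cup characters. Conversely, let $\eta$ be a cup character
of $W_n$, $n\geq1$. If its block has adjacent marks $(\circ,\epsilon)$ or $(\epsilon,\times)$, undo the
corresponding move in (\ref{moves}). If it has adjacent marks $(\circ,\times)$, replace them by a cup.
Otherwise the singles are consecutive and there is at least one cup; replace an innermost cup by
$(\times,\circ)$.

In each case we get a cup character $\gamma$ of $W_{n-1}$ with $\FF_i\gamma=\eta$ or $2\eta$. By
induction $\gamma$ is cellular. By Sec.~\ref{pres}, $\FF_i\gamma$ is a sum of cellular characters, and by
(\ref{rigid}) each of them equals $\eta$. This gives Theorem \ref{char}.
\epf

\end{document}
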